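# The amplitude threshold for shock formation in rotating shallow water, and stability of shock formation for symmetric hyperbolic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider pulses of width $\delta$ and amplitude $a$ for the two-dimensional rotating shallow water equations. A compressive pulse forms a shock when $a\ge C\delta^2$, up to amplitudes of order one. At small amplitude no preparation of the data is needed. When $a\le C^{-1}\delta^2$, the solution in the pulse region is smooth for all time. The shock statement follows from a general theorem: for any quasilinear symmetric hyperbolic system, in any dimension, shock formation in a simple fastest characteristic family is stable. This requires no smallness or symmetry, and no condition on the shape of the singular set.

## 1. Introduction

On $\mathbb R\times\mathbb T$ consider

$$D_th+h\operatorname{div}v=0,\qquad D_tv+\nabla h=(v_2,-v_1),\qquad D_t=\partial_t+v\cdot\nabla. \tag{1}$$

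Put $c=\sqrt h$ and $Y=(\tfrac12v_1+c-1,\ \tfrac12v_1-c+1,\ v_2)$. The components of $Y$ are the right-moving wave, the left-moving wave and the shear. We take short pulse data

$$Y(0,x)=a\,P(x_1/\delta,x_2),\qquad 0<a,\delta\le1, \tag{2}$$

where $P=(P_1,P_2,P_3)(s,y)$ is smooth and supported in $|s|\le1$. Set

$$m(P)=\max_{s\ge0,\ y\in\mathbb T}(-\partial_sP_1).$$

### Known results

**Rotating shallow water.** The best description of shock formation for (1) is due to Chen and Xie [1]. In our notation they take $a=\delta$ and $P_2,P_3=O(\delta)$, with a further compatibility condition on the vorticity and a normalized compression $m\ge1+O(\delta)$. They prove that a shock forms by time $1$, that $\nabla h$ and $\nabla v_1$ grow at least like $(T_*-t)^{-1}$, and that the gradient of the specific vorticity blows up. A remark there announces the range $a=\delta^{1+\iota}$, $|\iota|<1$.

Breakdown without a description of the singularity was proved in [2]. Global existence for small data with constant potential vorticity was proved in [3]. The recent paper [4] treats a one-dimensional pressureless model.

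**Other systems.** Without symmetry, shock formation is known in these settings:

- nondegenerate cusp-type blow-up (Alinhac [5]);
- quasilinear wave equations and irrotational fluids (Christodoulou [6], and recently [7, 8]);
- Euler flow near small-amplitude simple plane waves (Luk–Speck [9]);
- Euler flow for particular classes of steep data (Buckmaster–Shkoller–Vicol [10], Shkoller–Vicol [11]);
- systems in which the shock occurs in a distinguished scalar wave or transport equation (Speck [12]).

For general systems [13] and for magnetohydrodynamics [14], the stability and shock formation results I know of assume plane symmetry.

### Main result

**Theorem 1.** Let $\mathscr P$ be a set of profiles as above that is bounded in every $C^k$.

**(a) Shock formation.** For all $m_0,c_0>0$ there is $\varepsilon_0>0$ with the following property. Suppose $P\in\mathscr P$, $m(P)\ge m_0$, $c|_{t=0}\ge c_0$, and

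$$\varepsilon:=\delta^2/a+a\|P_2\|_{L^\infty}\le\varepsilon_0 .$$

Then a shock forms at a time

$$T_*=\frac\delta a\Big(\frac2{3m(P)}+o(1)\Big),$$

where $o(1)\to0$ uniformly as $\varepsilon\to0$. More precisely, there are characteristic surfaces $x_1=\Phi(t,s,x_2)$, $s\ge0$, with $\Phi(0,s,y)=s$, such that:

1. The solution exists, is smooth, and is determined by the data in $\{0\le t<T_*,\ x_1\ge\Phi(t,0,x_2)\}$. As functions of $(t,s,y)$, the quantities $\Phi$, $\log h$ and $v$ are $C^\infty$ up to and including $t=T_*$.
2. The Jacobian $\partial_s\Phi$ first vanishes at $t=T_*$, at points with $|x_1-T_*|\le C(\mathscr P,m_0)\delta$.
3. We have $\|\nabla(h,v)(t)\|_{L^\infty}=O((T_*-t)^{-1})$. At each fixed $(s,y)$ with $\partial_s\Phi(T_*,s,y)=0$,
$$(T_*-t)\,\partial_1v_1\to-\frac{2}{3(1+\Phi_y^2)},\qquad (T_*-t)\,\partial_1h\to-\frac{2c}{3\sqrt{1+\Phi_y^2}} .$$
4. The vorticity and the gradient of the potential vorticity $(1+\operatorname{curl}v)/h$ stay bounded. The gradient of $\operatorname{curl}v/h$ blows up at the rate $(T_*-t)^{-1}$.

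**(b) No shock below the threshold.** For every $\ell>0$ there are $\varepsilon_1,C>0$ such that, if $P\in\mathscr P$ and $a\le\varepsilon_1\delta^2$, the data determine a smooth solution on all of $\{t\ge0,\ x_1\ge t-\ell\delta\}$. There

$$|\nabla(h,v)|\le C\,a\,\delta^{-1}(1+\delta t)^{-2}.$$

### What is new

- The amplitude range is $\delta^2\lesssim a\le1$. It includes both endpoints excluded from the range announced in [1].
- For small $a$, in particular for $a=\delta$, the components $P_2$ and $P_3$ are arbitrary. The preparation conditions of [1] are removed.
- For $a=1$, both $P_1$ and $P_3$ may be arbitrarily large, provided the depth is positive. The initial vorticity may have size $1/\delta$.
- By (b), the lower bound on $a$ is sharp up to a constant factor. This is an effect of rotation: without the Coriolis term, a compressive simple plane wave breaks for every $a>0$.
- Theorem 2 below applies to general symmetric hyperbolic systems. It uses no wave equation and no Lorentzian metric.

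The results have limits. As in [1], we work ahead of a characteristic surface and up to the first singular time, and (b) says nothing about the region far behind the pulse. Theorem 2 covers only an extreme characteristic family. The number of derivatives it needs depends on the solution being perturbed, unlike in [9].

**Method and credit.** We use Alinhac's blow-up system [5] and his good unknown [15]. Christodoulou [6] discovered that high-order energies grow at a rate independent of the order; see also [9]. We obtain this property from one weighted estimate with two large parameters, and we replace his descent scheme by interpolation. Part (b) uses a compensating functional in the style of Shizuta and Kawashima [16].

**Standard tools** [17]. We use local existence of smooth solutions to quasilinear symmetric hyperbolic systems, and their continuation while the $C^1$ norm is bounded. We also use Sobolev embedding, Sobolev interpolation, and the Gagliardo–Nirenberg–Moser inequalities

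$$\Big\|\prod_{l=1}^j\partial^{\beta_l}f\Big\|_{L^2}\le C\|f\|_{L^\infty}^{j-1}\|f\|_{H^k}\quad\Big(\sum|\beta_l|\le k\Big),\qquad \|\partial f\|_{L^4}^2\le C\|f\|_{L^2}\|f\|_{C^2}. \tag{3}$$

These hold uniformly on products of intervals and circles whose lengths are bounded above and below.

## 2. The general stability theorem

On $\mathbb R\times\mathbb T^{d-1}$ consider

$$\sum_{\mu=0}^dA^\mu(\mathbf U)\,\partial_{x_\mu}\mathbf U=F(\mathbf U),\qquad x_0=t,\quad F(0)=0. \tag{4}$$

The matrices $A^\mu$ are symmetric. They and $F$ depend smoothly on $\mathbf U$ and on a finite-dimensional parameter $\sigma$, which we usually suppress. Let $p=(p_2,\dots,p_d)$.

**Hypothesis (H).** There is a smooth function $\lambda(U,p,\sigma)$ on an open set $\mathcal O$ such that, with $B=\lambda A^0-A^1+\sum_{j\ge2}p_jA^j$,

$$A^0\ge0,\qquad B\ge0,\qquad \dim\ker B=1,\qquad A^0+B>0\qquad\text{on }\mathcal O.$$

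When $A^0>0$, this says exactly that $\lambda$ is the largest characteristic speed in the direction $(1,-p)$ and is simple. We allow $A^0$ to degenerate so as to include singular limits. Let $r$ be a unit vector in $\ker B$. It is locally smooth, and its sign will not matter.

We use coordinates $(t,s,y)$, with $x_1=\phi(t,s,y)$ and $y=(x_2,\dots,x_d)$. The repeated index $i$ runs over the tangential variables $t,y$. Put

$$J=\phi_s,\qquad \Sigma=[0,1]\times\mathbb T^{d-1},\qquad \Omega_T=[0,T]\times\Sigma .$$

Until Section 7, $\partial^\alpha$ and the norms $C^k$, $H^k$ include time derivatives.

**Definition.** A *lifted solution* on $[0,T]$ is a pair $W=(U,\phi)$, smooth on $[0,T]\times[0,\infty)\times\mathbb T^{d-1}$, with $(U,\nabla_y\phi,\sigma)\in\mathcal O$, equal to $(0,s+\lambda(0,0)t)$ for $s\ge1$, and satisfying

$$\begin{aligned}\mathcal N_1(W)&:=\phi_s\,(A^i\partial_iU-F)-(\partial_i\phi\,A^i-A^1)\,U_s=0,\\ \mathcal N_2(W)&:=\phi_t-\lambda(U,\nabla_y\phi)=0.\end{aligned} \tag{5}$$

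It *forms a shock at $T>0$* if $J>0$ for $t<T$, $\min J(T,\cdot)=0$, and $J_t<0$ at every zero of $J$.

Write $G=A^i\partial_iU-F$. Then the first equation reads $JG=BU_s$. Where $J>0$,

$$\partial_{x_1}=J^{-1}\partial_s,\qquad \partial_{x_i}=\partial_i-(\partial_i\phi)J^{-1}\partial_s,\qquad \mathcal A:=JA^i\partial_i-B\partial_s=J\sum_\mu A^\mu\partial_{x_\mu}. \tag{6}$$

So $\mathbf U(t,\phi,y)=U(t,s,y)$ defines a solution of (4) in $\{x_1\ge\phi(t,0,y)\}$.

Call smooth data $(U_0,\phi_0)$ *admissible* if $\partial_s\phi_0>0$, $(U_0,\nabla_y\phi_0,\sigma)\in\mathcal O$, and $(U_0,\phi_0)=(0,s)$ for $s\ge1$. When $A^0>0$, equations (5) determine all time derivatives at $t=0$ from such data.

**Theorem 2.** Assume (H). Let $\bar W$ be a lifted solution with parameter $\bar\sigma$ that forms a shock at $\bar T$. Extend $\bar W$ smoothly past $\bar T$ in any way. For every $l\in\mathbb N$ and $\epsilon>0$ there are $k\in\mathbb N$ and $\epsilon'>0$ with the following property.

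Suppose $A^0>0$ for the parameter $\sigma$, and admissible data satisfy

$$|\sigma-\bar\sigma|+\max_{|\alpha|\le k}\big\|\partial^\alpha(W-\bar W)|_{t=0}\big\|_{L^\infty(\Sigma)}\le\epsilon' .$$

Then they launch a lifted solution $W$ that forms a shock at a time $T$, and

$$|T-\bar T|+\|W-\bar W\|_{C^l(\Omega_T)}\le\epsilon .$$

In particular, for a fixed system with $A^0>0$, the admissible data that form a shock are an open set in $C^\infty$.

**Corollary 3.** Let $A^0>0$ and $F=0$. Let $\bar U(s)$ be smooth and vanish for $s\ge1$, with $(\bar U,0,\sigma)\in\mathcal O$ and $\bar U'\parallel r(\bar U,0)$. Suppose $m=\max_{s\ge0}(-\partial_s\lambda(\bar U,0))>0$. Then all admissible data sufficiently close in $C^\infty$ to $(\bar U,s)$ form a shock at a time close to $1/m$.

*Proof.* The pair $(\bar U(s),\,s+t\lambda(\bar U(s),0))$ is a lifted solution that forms a shock at $1/m$. ∎

Thus compressive simple plane waves of any amplitude are stable. This applies, for example, to fast waves in the symmetric form of ideal compressible magnetohydrodynamics, whose speed is simple when the transverse magnetic field does not vanish.

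We first record two elementary facts.

**Lemma 4 (local theory).** If $A^0>0$, admissible data launch a unique lifted solution with $J>0$ for a short time. A lifted solution with $J>0$ on $[0,T]$ continues past $T$. The function $\mathbf U$ is the only $C^1$ solution of (4) in $\{x_1\ge\phi(t,0,y)\}$ with its data.

*Proof.* If $\mathbf U'$ is another solution, then $Z=\mathbf U'-\mathbf U$ satisfies $\sum A^\mu(\mathbf U)\partial_{x_\mu}Z=O(|Z|)$ locally. The outgoing energy flux through $x_1=\phi(t,0,y)$ is $Z\cdot BZ\ge0$. The energy inequality gives $Z=0$.

For existence, modify the coefficients away from the range of $U_0$ so that (4) is symmetric hyperbolic for all $\mathbf U$. Extend the Cartesian data to a compactly supported function and solve (4) for a short time. By the preceding argument applied to the zero solution, $\mathbf U=0$ for $x_1\ge1+\lambda(0,0)t$.

Now solve $\phi_t=\lambda(\mathbf U(t,\phi,y),\nabla_y\phi)$ by characteristics, with $s$ as a parameter. Its smooth solution is unique, so the lifted solution is unique. To continue past $T$, restart at $T$. The two pieces join smoothly because (5) determines all time derivatives there. ∎

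**Lemma 5 (rates).**

(i) If $J\ge0$ and $\max(J,-J_t)\ge\kappa>0$ on $\Omega_T$, then $J\ge\kappa\min(1,T-t)$.

(ii) If $W$ forms a shock at $T$, then $|\nabla\mathbf U|\le C/(T-t)$. At each fixed $(s,y)$ with $J(T,s,y)=0$,

$$(T-t)\,\partial_{x_1}\mathbf U\to-\,r/(\lambda_Ur)\qquad\text{as }t\to T.$$

*Proof.* (i) Once $J<\kappa$ at some $(s,y)$, it decreases at rate at least $\kappa$ until time $T$, where it is still nonnegative.

(ii) By compactness, (i) applies with some $\kappa$. This gives the upper bound. At a zero of $J(T,\cdot)$ we have $BU_s=0$, so $U_s=\beta r$. Also $\nabla_yJ=0$ there, because the zero is a minimum. Differentiating $\phi_t=\lambda$ in $s$ gives $\beta\lambda_Ur=J_t<0$. Hence $(T-t)U_s/J\to-U_s/J_t=-r/(\lambda_Ur)$. ∎

## 3. A weighted linear estimate

Fix a compact set $\mathcal K\subset\mathcal O$ and $M\ge1$. Write $\rho=T-t$. A lifted solution on $[0,T]$ is *controlled* if $T\le M$ and, on $\Omega_T$,

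$$(U,\nabla_y\phi,\sigma)\in\mathcal K,\qquad \|W\|_{C^3}\le M,\qquad J>0,\qquad J\ge\rho/M .$$

No constant below depends on $\min J$. Let $L_1,L_2$ be the linearizations of $\mathcal N_1,\mathcal N_2$ at $W$. For $\dot W=(\dot U,\dot\phi)$ put

$$e(\dot W)^2=|\dot U|^2+\dot\phi^2/\rho^2 .$$

**Lemma 6.** There are $\gamma\ge2$ and $C$, depending only on the system, $\mathcal K$ and $M$, with the following property. Let $W$ be controlled, let $K\ge\gamma$, and put $\omega=\rho^\gamma e^{K(s-t)}$. Then every smooth $\dot W$ with $\dot U|_{s=1}=0$ satisfies

$$\int_{\Omega_T}\omega\,e(\dot W)^2\le Ce^K\|\dot W(0)\|_{L^2(\Sigma)}^2+C\int_{\Omega_T}\omega\left(\frac{|r\cdot L_1\dot W|^2}{1+KJ}+\frac{|L_1\dot W|^2}{K}+\frac{|L_2\dot W|^2}{1+K\rho}\right).$$

*Proof.* Until the last step, $C$ and $\kappa>0$ are independent of $\gamma$ and $K$. Put

$$q=U_s/J=\partial_{x_1}\mathbf U,\qquad V=\dot U-\dot\phi\,q,\qquad g=\dot\phi/\rho .$$

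Since $|q|\le C/\rho$, the quantity $e(\dot W)^2$ is comparable to $|V|^2+g^2$.

*The equation for $V$.* Using $G=Bq$ and $U_s=Jq$,

$$L_1\dot W=\mathcal A\dot U+\dot\phi_sG-(\partial_i\dot\phi)A^iU_s+O(|\dot U|)=\mathcal AV+\dot\phi\,\mathcal Aq+O(|\dot U|).$$

The Cartesian first derivatives of $\mathbf U$ are $O(1/J)$. Differentiating (4) in $x_1$ therefore gives $\sum A^\mu\partial_{x_\mu}q=O(J^{-2})$. By (6), $|\mathcal Aq|\le C/J\le C/\rho$. Thus

$$\mathcal AV=L_1\dot W+O(|V|+|g|).$$

Multiply by $2\omega V$ and integrate by parts over $\Omega_T$. The matrix $\partial_i(JA^i)-\partial_sB$ is bounded. The boundary terms at $t=T$ and $s=1$ vanish, since $\omega=0$ and $V=0$ there respectively. The term at $s=0$ is $\int\omega\,V\cdot BV\ge0$ and can be dropped. We get

$$\int\omega\,V\cdot\Big[\Big(\frac\gamma\rho+K\Big)JA^0+KB\Big]V\le D_1+C\int\omega(|V|^2+g^2)+2\int\omega\,V\cdot L_1\dot W,$$

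where $D_1=\int_{t=0}\omega J\,V\cdot A^0V$.

Because $\rho/M\le J\le M$ and $K\ge\gamma$, the matrix in brackets is at least

$$\frac{\gamma+KJ}{3M}(A^0+B)+\frac K3B .$$

Let $V_\perp=V-(r\cdot V)r$. By (H), the left side is therefore at least

$$\kappa\int\omega\big[(\gamma+KJ)|V|^2+K|V_\perp|^2\big].$$

On the right, use $|V\cdot L_1\dot W|\le|V||r\cdot L_1\dot W|+|V_\perp||L_1\dot W|$ and Young's inequality. This gives

$$\kappa(\gamma-1)\int\omega|V|^2\le D_1+C\int\omega\Big(|V|^2+g^2+\frac{|r\cdot L_1\dot W|^2}{1+KJ}+\frac{|L_1\dot W|^2}K\Big). \tag{7}$$

*The equation for $\dot\phi$.* We have

$$\dot\phi_t-\lambda_p\cdot\nabla_y\dot\phi=L_2\dot W+\lambda_U\dot U .$$

Multiply by $2\omega\dot\phi/\rho$ and integrate. With $D_2=\int_{t=0}\omega\dot\phi^2/\rho$,

$$\int\omega(\gamma-1+K\rho)g^2\le D_2+C\int\omega(|V|^2+g^2)+2\int\omega\,g\,L_2\dot W .$$

Hence

$$(\gamma-2)\int\omega g^2\le D_2+C\int\omega(|V|^2+g^2)+\int\omega\frac{|L_2\dot W|^2}{1+K\rho}. \tag{8}$$

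Add (7) and (8), and fix $\gamma$ large enough to absorb $C\int\omega(|V|^2+g^2)$. Finally, $D_1+D_2\le CT^{\gamma-2}e^K\|\dot W(0)\|_{L^2}^2$, and $T\le M$. ∎

We will also use the identity

$$\int_{\Omega_T}\rho^\gamma|f|^2=\gamma\int_0^T(T-t)^{\gamma-1}\|f\|_{L^2(\Omega_t)}^2\,dt. \tag{9}$$

## 4. Uniform regularity

**Proposition 7.** Let $W$ be controlled on $[0,T]$. For every $k$, the norm $\|W\|_{C^k(\Omega_T)}$ is bounded in terms of $k$, $\mathcal K$, $M$ and bounds on finitely many space-time derivatives of $W$ at $t=0$.

*Proof.* Fix $N\ge5$. Constants $C_N$, and those implicit in $O(\cdot)$, may depend on $N,\mathcal K,M$ and the initial derivatives of order at most $2N$. The exponent $\gamma$ of Lemma 6 does not depend on $N$.

Extend $W$ to $-1\le t\le0$ by its Taylor polynomial of degree $N$ in $t$. Put $\tilde\Omega_t=[-1,t]\times\Sigma$. The calculus inequalities hold uniformly on these sets for $0\le t\le M$.

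*Step 1: lower-order terms.* Let $\mathcal R$ be $1$ plus the sum of all products

$$\prod_{l=1}^j|\partial^{k_l}W|,\qquad 4\le k_l\le N-1,\qquad \sum(k_l-1)\le N .$$

If $j\ge2$, then $\sum(k_l-3)\le N-4$, and we apply (3) to $\partial^3W$. The case $j=1$ is immediate. So

$$\|\mathcal R\|_{L^2(\Omega_t)}\le C_N\big(1+\|W\|_{H^{N-1}(\tilde\Omega_t)}\big).$$

By interpolation, for every $\epsilon>0$,

$$\|\mathcal R\|_{L^2(\Omega_t)}^2\le\epsilon\|\partial^NW\|_{L^2(\Omega_t)}^2+C_{N,\epsilon}. \tag{10}$$

When a smooth function of $(W,\partial W)$ is differentiated at most $N$ times, each term with no factor of order $N$ or $N+1$ is $O(\mathcal R)$. In a term with a factor of order $N$, all other factors have order at most $2$ and are bounded.

*Step 2: commuting.* For $|\alpha|=N$, differentiating (5) therefore gives

$$L_1\partial^\alpha W=-Z_\alpha+O(|\partial^N\phi|+\mathcal R),\qquad L_2\partial^\alpha W=O(|\partial^N\phi|+\mathcal R),$$

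where, with $j$ running over all the variables $t,s,y$,

$$Z_\alpha=\sum_j\alpha_j\big[\partial_j(JA^i)\,\partial_i-(\partial_jB)\,\partial_s\big]\partial^{\alpha-e_j}U .$$

Clearly $Z_\alpha=O(|\partial^NU|)$. We claim that its $r$-component gains a factor $J$:

$$r\cdot Z_\alpha=O(J|\partial^NU|+|\partial^N\phi|+\mathcal R). \tag{11}$$

Let $|\beta|=N-1$. From $JG=BU_s$ and $J>0$ we get $r\cdot G=0$. Applying $\partial^\beta$ to this identity and to $BU_s=JG$ gives

$$r\cdot A^i\partial_i\partial^\beta U=O(|\partial^N\phi|+\mathcal R),\qquad B\,\partial_s\partial^\beta U=O(J|\partial^NU|+|\partial^N\phi|+\mathcal R).$$

The first relation handles the first term of $Z_\alpha$, because $\partial_j(JA^i)=(\partial_jJ)A^i+J\partial_jA^i$. The second handles the second term, because $Br=0$ implies $r^{\mathsf T}\partial_jB=-(\partial_jr)^{\mathsf T}B$. This proves (11).

*Step 3: the energy bound.* Let $e_N^2=\sum_{|\alpha|=N}e(\partial^\alpha W)^2$. Then $|\partial^N\phi|\le\rho e_N\le MJe_N$. So

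$$|L_1\partial^\alpha W|\le C_N(e_N+\mathcal R),\quad |r\cdot L_1\partial^\alpha W|\le C_N(Je_N+\mathcal R),\quad |L_2\partial^\alpha W|\le C_N(\rho e_N+\mathcal R).$$

Both $J^2/(1+KJ)$ and $\rho^2/(1+K\rho)$ are at most $M/K$. Lemma 6 gives

$$\int\omega e_N^2\le C_Ne^K+\frac{C_N}K\int\omega e_N^2+C_N\int\omega\mathcal R^2 .$$

All these integrals are finite, since $W$ is smooth and $\gamma\ge2$. Fix $K\ge\max(\gamma,2C_N)$ and absorb the middle term. Now $\omega$ is comparable to $\rho^\gamma$, so with a new constant

$$\int\rho^\gamma|\partial^NW|^2\le C_N\Big(1+\int\rho^\gamma\mathcal R^2\Big).$$

By (9) and (10) with small $\epsilon$, the left side is at most $C_N$. Consequently

$$\|W\|_{H^N(\tilde\Omega_t)}\le C_N(T-t)^{-\gamma/2}.$$

*Step 4: interpolation.* Put $l=k+d+2$ and choose $N\ge\gamma l$. Then

$$\|W\|_{C^{k+1}(\Omega_t)}\le C_N\|W\|_{L^2(\tilde\Omega_t)}^{1-l/N}\|W\|_{H^N(\tilde\Omega_t)}^{l/N}\le C_N(T-t)^{-1/2}.$$

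Thus $\partial_t\partial^\alpha W$ is bounded by an integrable function of $t$ for each $|\alpha|\le k$. Integrating from $t=0$ proves the proposition. ∎

## 5. Proof of Theorem 2

Arguing by contradiction, it suffices to consider a sequence of parameters $\sigma_n\to\bar\sigma$ and data for which every $\partial^\alpha(W_n-\bar W)|_{t=0}$ tends to zero uniformly. We must show, along a subsequence, that $W_n$ forms a shock at a time $T_n\to\bar T$ and that $\|W_n-\bar W\|_{C^l(\Omega_{T_n})}\to0$ for every $l$.

*Setup.* Choose $\kappa>0$ so small that $\max(\bar J,-\bar J_t)\ge2\kappa$ on $\Omega_{\bar T+\kappa}$. We also require that the closed $\kappa$-neighbourhood $\mathcal K$, in the maximum norm, of the range of $(\bar U,\nabla_y\bar\phi,\bar\sigma)$ on this set lie in $\mathcal O$.

Let $\epsilon_*\in(0,\kappa)$ be a number to be fixed below. Let $T_n$ be the supremum of those $T\le\bar T+\kappa$ for which $W_n$ exists on $[0,T]$ with

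$$J_n>0,\qquad \|W_n-\bar W\|_{C^3(\Omega_T)}\le\epsilon_* .$$

By Lemma 4, $T_n>0$ for large $n$.

For $T<T_n$ we have $\max(J_n,-\partial_tJ_n)\ge\kappa$ on $\Omega_T$. By Lemma 5(i), $W_n$ is controlled on $[0,T]$, with $M$ independent of $n$, $T$ and $\epsilon_*$. By Proposition 7, $W_n$ extends smoothly to $t=T_n$, and

$$\sup_n\|W_n\|_{C^k(\Omega_{T_n})}<\infty\quad\text{for all }k,\qquad J_n\ge(T_n-t)/M. \tag{12}$$

*Convergence.* Put $T_n'=\min(T_n,\bar T)$ and $\dot W=\bar W-W_n$. Take $T<T_n'$, and linearize at $W_n$ with parameter $\sigma_n$. Taylor's formula gives

$$|L_1\dot W|+|L_2\dot W|\le C\big(|\dot W|^2+|\partial\dot W|^2+|\sigma_n-\bar\sigma|\big).$$

Extend $\dot W$ to $-1\le t\le0$ by its quadratic Taylor polynomial in $t$, which is $o(1)$ in $C^2$. The second inequality in (3), applied on $\tilde\Omega_t$, gives

$$\|L_1\dot W\|_{L^2(\Omega_t)}+\|L_2\dot W\|_{L^2(\Omega_t)}\le C\epsilon_*\|\dot W\|_{L^2(\Omega_t)}+o(1),$$

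uniformly for $t\le T$. By (9) and Lemma 6 with $K=\gamma$,

$$\int_{\Omega_T}\rho^\gamma|\dot W|^2\le C\epsilon_*^2\int_{\Omega_T}\rho^\gamma|\dot W|^2+o(1).$$

Here $C$ depends only on $\mathcal K$ and $M$. Fix $\epsilon_*$ with $C\epsilon_*^2\le\frac12$ and let $T\uparrow T_n'$. Then

$$\int_{\Omega_{T_n'}}(T_n'-t)^\gamma|W_n-\bar W|^2\to0. \tag{13}$$

Pass to a subsequence along which $T_n$ converges. Then $\|W_n-\bar W\|_{C^l(\Omega_{T_n'})}\to0$ for every $l$. If $T_n\to0$, this follows from (12) and the convergence at $t=0$. Otherwise it follows from (12), (13) and the Arzelà–Ascoli theorem.

Whenever $T_n>\bar T$, (12) gives

$$T_n-\bar T\le M\min J_n(\bar T,\cdot)=o(1).$$

So $\lim T_n\le\bar T$. Using (12) again, the convergence holds on all of $\Omega_{T_n}$.

*The shock.* For large $n$ we now have $T_n<\bar T+\kappa$ and $\|W_n-\bar W\|_{C^3(\Omega_{T_n})}<\epsilon_*$. If $J_n(T_n,\cdot)$ were positive, Lemma 4 would contradict the definition of $T_n$. So it has a zero, and $\partial_tJ_n\le-\kappa$ at every zero. Thus $W_n$ forms a shock at $T_n$. Finally $\min\bar J(T_n,\cdot)\to0$, which forces $T_n\to\bar T$. ∎

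## 6. Proof of Theorem 1(a)

### 6.1 Rescaling

In the variables $Y$ we have $v_1=Y_1+Y_2$ and $c=1+\frac12(Y_1-Y_2)$. System (1) becomes

$$S\partial_tY+\big[\operatorname{diag}(2,-2,0)+H^1(Y)\big]\partial_1Y+\big[E+H^2(Y)\big]\partial_2Y=RY,$$

where

$$S=\operatorname{diag}(2,2,1),\qquad E=\begin{pmatrix}0&0&1\\0&0&-1\\1&-1&0\end{pmatrix},\qquad R=\begin{pmatrix}0&0&1\\0&0&1\\-1&-1&0\end{pmatrix},$$

$$H^1(Y)=\operatorname{diag}(3Y_1+Y_2,\ Y_1+3Y_2,\ Y_1+Y_2),\qquad H^2(Y)=Y_3S+\tfrac12(Y_1-Y_2)E .$$

For positive $\eta,\nu$ with $\eta\nu=\delta$, set

$$Y=\eta^2u,\qquad \tau=\eta^2t/\delta,\qquad X=(x_1-t)/\delta,\qquad y=x_2 .$$

With $\Lambda=\operatorname{diag}(0,4,1)$ the system is

$$S\partial_\tau u-\eta^{-2}\Lambda\partial_Xu+\nu\eta^{-1}(E\partial_y-R)u+Q=0,\qquad Q=H^1(u)\partial_Xu+\nu\eta H^2(u)\partial_yu. \tag{14}$$

Now write $u=(w,\eta z_1,\eta z_2)$ and multiply the last two equations by $\eta$. For $\mathbf U=(w,z_1,z_2)$ we obtain a system of the form (4) in $(\tau,X,y)$, with $c=1+\frac{\eta^2}2(w-\eta z_1)$ and

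$$\begin{aligned}A^0&=\operatorname{diag}(2,2\eta^2,\eta^2),\\ A^1&=\operatorname{diag}\big(3w+\eta z_1,\ -4+\eta^2(w+3\eta z_1),\ -1+\eta^2(w+\eta z_1)\big),\\ A^2&=\nu\eta^2z_2A^0+\nu c\begin{pmatrix}0&0&1\\0&0&-\eta\\1&-\eta&0\end{pmatrix},\qquad F=\nu\,(z_2,\ \eta z_2,\ -w-\eta z_1).\end{aligned} \tag{15}$$

These coefficients are smooth in $\sigma=(\eta,\nu)\in\mathbb R^2$, including at $\eta=0$. Put

$$\varsigma=\sqrt{1+\nu^2\eta^2p^2},\qquad \lambda=\frac32w+\frac\eta2z_1-\nu\eta^2pz_2+\frac{c\,\nu^2p^2}{1+\varsigma}.$$

A direct computation of $B=\lambda A^0-A^1+pA^2$ gives

$$\xi\cdot B\xi=\frac{2c}{1+\varsigma}\Big(\nu p\,\xi_1+\frac{1+\varsigma}2\xi_3\Big)^2+2c(1+\varsigma)\Big(\xi_2-\frac{\eta\nu p}{2(1+\varsigma)}\xi_3\Big)^2 .$$

For $c>0$ this form is nonnegative, and its kernel is spanned by a vector with $\xi_1=1$. So (H) holds on $\mathcal O=\{c>0\}$.

For part (a), take $\eta=\sqrt a$, so that $\nu^2=\delta^2/a$ and $u(0)=P$. By compactness it suffices to treat a sequence of data with $\varepsilon\to0$, $\eta\to\bar\eta\in[0,1]$, and $P\to\bar P$ in $C^\infty$. Then $\nu\to0$ and $m(\bar P)\ge m_0$. We show that the lifted solution with $\phi|_{\tau=0}=s$ forms a shock at a time tending to $\bar T=2/(3m(\bar P))$.

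### 6.2 The limit solution

For $\nu=0$ we have $A^2=0$, $F=0$ and $B=c\Lambda$. System (5) is solved by

$$\bar w=\bar P_1(s,y),\qquad \bar z_1=0,\qquad \bar\phi=s+\tfrac32\tau\bar P_1(s,y),$$

together with any $\bar z_2$ satisfying

$$\bar\eta^2\bar J\,\partial_\tau\bar z_2=\bar c\,\partial_s\bar z_2,\qquad \bar J=1+\tfrac32\tau\,\partial_s\bar P_1,\qquad \bar c=1+\tfrac12\bar\eta^2\bar P_1. \tag{16}$$

If $\bar\eta=0$, take $\bar z_2=0$.

If $\bar\eta>0$, then $\varepsilon\to0$ forces $\bar P_2=0$, so $\bar c\ge c_0$. Define the smooth function $s^*(\tau,s,y)\ge s$ by

$$\int_s^{s^*}\bar c(s',y)^2\,ds'=\tau\,\bar c(s,y)^3/\bar\eta^2 .$$

Differentiation gives $\bar c(s^*,y)^2\partial_\tau s^*=\bar c^3/\bar\eta^2$ and $\bar c(s^*,y)^2\partial_ss^*=\bar c^2\bar J$. Hence $\bar z_2=\bar P_3(s^*,y)/\bar\eta$ solves (16).

In both cases $\bar W$ is a lifted solution for $\bar\sigma=(\bar\eta,0)$, and it forms a shock at $\bar T$.

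If $\bar\eta>0$, the data $(P_1,P_2/\eta,P_3/\eta)$ converge in $C^\infty$ to those of $\bar W$. Since $A^0$ is uniformly invertible, the initial time derivatives converge too. Theorem 2 gives the claim in this case.

### 6.3 The initial layer when $\eta\to0$

Now $z$ may initially have size $1/\eta$. We show that the hypothesis of Theorem 2 holds after a time $O(\eta^2)$.

Use the fast time $\theta=\tau/\eta^2$. In (14) the linear terms conserve the $S$-weighted spatial Sobolev norms, and in the time $\theta$ the nonlinearity carries a factor $\eta^2$. By the standard energy estimate, for each fixed $\Theta$ and small $\eta$, the solution $u$ exists on $[0,\Theta]\times\mathbb R\times\mathbb T$, with each $(\theta,X,y)$-derivative uniformly bounded. It vanishes for $X\ge1$, as in Lemma 4. The first row of (14) gives $\partial_\theta w=O(\eta)$ in every $C^k$. So

$$w(\theta,\cdot)\to\bar P_1\quad\text{in }C^\infty\text{ for each fixed }\theta. \tag{17}$$

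Write $f\prec b$ if there is $\theta_0$ such that, for all $\Theta>\theta_0$ and all $k$, the $C^k$ norm of $f$ in the variables $(\theta,X,y)$ on $[\theta_0,\Theta]\times[-1,\infty)\times\mathbb T$ is $O(b)$ along the sequence.

If $f=0$ for $X\ge1$ and $\mu\in\{1,2\}$, then for $X\ge-1$ and $\theta\ge2$,

$$f(\theta,X,y)=\int_0^2\big[(\partial_\theta-\mu\partial_X)f\big](\theta-\theta',X+\mu\theta',y)\,d\theta' .$$

Therefore

$$(\partial_\theta-\mu\partial_X)f\prec b\quad\Longrightarrow\quad f\prec b. \tag{18}$$

Applied to the last two rows of (14), this gives $u_2,u_3\prec\eta$. That is, $\mathbf U\prec1$.

System (15) has the form

$$\partial_\theta w=\eta^2f_0,\qquad (\partial_\theta-2\partial_X)z_1=\eta f_1,\qquad (\partial_\theta-\partial_X)z_2=-\nu(1+\partial_y)w+\eta f_2, \tag{19}$$

where the $f_j$ are polynomials in $\eta,\nu,\mathbf U,\partial_X\mathbf U,\partial_y\mathbf U$. We claim that

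$$\partial_\theta^j\mathbf U\prec\eta^{2j},\qquad\text{that is,}\qquad \partial_\tau^j\mathbf U\prec1,\qquad\text{for every }j. \tag{20}$$

Assume this for all orders below $j$. The first equation in (19) and Leibniz's rule give $\partial_\theta^jw\prec\eta^{2j}$. Suppose $\partial_\theta^jz\prec\eta^l$ for an integer $l<2j$; this holds for $l=0$. Then $\partial_\theta^j$ of the last two right sides in (19) is $\prec\eta^{l+1}$. By (18), $\partial_\theta^jz\prec\eta^{l+1}$. After $2j$ steps we obtain (20).

By (19) and (20), $\partial_X\partial_\tau^jz\prec\eta+\nu$. Integrating from $X=1$, and using the first row of (15), we get for every $j$

$$\partial_\tau^jz\prec\eta+\nu,\qquad \partial_\tau^j\big(w_\tau+\tfrac32ww_X\big)\prec\eta+\nu. \tag{21}$$

Fix $k$. By (17) and (21) there is a fixed $\theta_0$ with the following property. At $\tau_0=\eta^2\theta_0$, all $(\tau,X,y)$-derivatives of $\mathbf U$ of order at most $k$ converge uniformly on $X\ge-1$. Their limits are the derivatives at $\tau=0$ of $(\mathbf w,0,0)$, where $\mathbf w_\tau+\frac32\mathbf w\mathbf w_X=0$ and $\mathbf w(0)=\bar P_1$. This is the Cartesian form of $\bar W$.

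It remains to follow $\phi$ through the layer. It solves $\partial_\theta\phi=\eta^2\lambda$ with $\phi|_{\theta=0}=s$. Here $\lambda$ is a smooth function of $(u,p,\eta,\nu)$, and $u$ is bounded in every $C^k$. The method of characteristics gives a smooth solution on $0\le\theta\le\theta_0$, with $\phi-s\to0$ in every $C^k$.

By repeated use of $\phi_\tau=\lambda$, each derivative of $W$ of order at most $k$ at $\tau_0$ is a smooth expression in $\sigma$, spatial derivatives of $\phi$, and Cartesian derivatives of $\mathbf U$ of order at most $k$. So it converges to the corresponding derivative of $\bar W$ at $\tau=0$.

Take $k$ from Theorem 2 and apply that theorem with initial time $\tau_0$. Since $\tau_0\to0$, the claim follows in this case too.

### 6.4 The description of the singularity

Undo the scaling by setting $\Phi(t,s,y)=t+\delta\phi(at/\delta,s/\delta,y)$. This gives the formula for $T_*$ and statement 1. Statement 2 holds because $\phi$ is close to $\bar\phi$ on $0\le s\le1$.

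In the original variables, with $p=\Phi_y$,

$$\lambda=v_1-pv_2+c\sqrt{1+p^2}.$$

The vector $r$ is proportional to the variation $(\dot h,\dot v_1,\dot v_2)=(c\sqrt{1+p^2},\,1,\,-p)$. The derivative of $\lambda$ along this variation is $\frac32(1+p^2)$. Lemma 5(ii) now gives statement 3.

For statement 4, call a function *regular* if it is smooth in $(t,s,y)$ up to $T_*$. By (6), with $\partial_t$ and $\partial_y$ taken at fixed $s$,

$$D_t=\partial_t+v_2\partial_y-c\sqrt{1+p^2}\,\partial_{x_1},\qquad (p,1)\cdot\nabla=\partial_y .$$

Taking the scalar product of the momentum equation with $(p,1)$ shows that $(p,1)\cdot\partial_{x_1}v$ is regular. Hence so is

$$\operatorname{curl}v=(p,1)\cdot\partial_{x_1}v-\partial_yv_1 .$$

Thus $\Pi=(1+\operatorname{curl}v)/h$ is regular. The conservation law $D_t\Pi=0$ shows that $\partial_{x_1}\Pi$ is regular, and so is $\nabla\Pi$. Since $\operatorname{curl}v/h=\Pi-1/h$, statement 4 follows from statement 3. ∎

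## 7. Proof of Theorem 1(b)

Use (14) with $\eta=\delta\le1$ and $\nu=1$. Then $\tau=\delta t$ and $u(0)=\vartheta P$, where $\vartheta=a/\delta^2$. As before, $z=(u_2,u_3)/\eta$, and $u=0$ for $X\ge1$.

We work in the region $X\ge b(\tau)$, where

$$b(\tau)=-\ell-(1+\tau)^{-1},\qquad b'=(1+\tau)^{-2}.$$

In this section $\partial^\alpha$ denotes derivatives in $(X,y)$ only, and constants are independent of $\eta$ and $\vartheta$. Define

$$\langle f,g\rangle_k=\sum_{|\alpha|\le k}\int_{X\ge b}e^X\,\partial^\alpha f\cdot\partial^\alpha g,\qquad \mathcal E_k=\langle Su,u\rangle_k,\qquad \Gamma_k=b'\sum_{|\alpha|\le k}\int_{X=b}e^X|\partial^\alpha u|^2dy,$$

and let $\|\cdot\|_k$ be the norm of $\langle\cdot,\cdot\rangle_k$. Make the bootstrap assumption

$$\|u(\tau)\|_{C^1}\le\tfrac18(1+\tau)^{-2}. \tag{22}$$

Then $c\ge7/8$, and the boundary matrix satisfies

$$b'S+\eta^{-2}\Lambda-H^1(u)\ge\tfrac12b'I .$$

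So no boundary condition is needed, and the solution in this region is determined by its data.

*Energy.* The operator $E\partial_y-R$ is skew-adjoint. Integrating the $\Lambda$-term by parts against $e^X$ produces $\eta^{-2}\langle\Lambda u,u\rangle_k\ge\|z\|_k^2$. By symmetry of $H^1,H^2$ and (3), the interior contribution of $Q$ is at most $C_k\|u\|_{C^1}\mathcal E_k$. Hence, for every $k\ge3$,

$$\mathcal E_k'+\|z\|_k^2+\tfrac12\Gamma_k\le C_k(1+\tau)^{-2}\mathcal E_k. \tag{23}$$

*Damping of $u_1$ through rotation.* The first and third rows of (14) are

$$2\partial_\tau u_1=(1-\partial_y)z_2-Q_1,\qquad \eta\,\partial_\tau u_3=\partial_Xz_2-(1+\partial_y)u_1-\eta(1-\partial_y)z_1-\eta Q_3 .$$

The undifferentiated terms here come from the Coriolis force. Let $\mathcal T=(1-\partial_y)^{-1}$, a contraction on $L^2(\mathbb T)$, and put

$$I_k=\eta\,\langle u_3,\mathcal Tu_1\rangle_{k-1}.$$

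Since $\langle(1+\partial_y)u_1,\mathcal Tu_1\rangle_{k-1}=\|u_1\|_{k-1}^2$, we find

$$I_k'=-\|u_1\|_{k-1}^2+\big\langle\partial_Xz_2-\eta(1-\partial_y)z_1,\ \mathcal Tu_1\big\rangle_{k-1}+\frac{\eta^2}2\|z_2\|_{k-1}^2+O\big(\Gamma_k+\|u\|_{C^1}\mathcal E_k\big).$$

The term $\Gamma_k$ comes from the motion of the boundary. Therefore

$$I_k'+\tfrac12\|u_1\|_{k-1}^2\le C_k\big(\|z\|_k^2+\Gamma_k+(1+\tau)^{-2}\mathcal E_k\big). \tag{24}$$

*Decay.* For $3\le k\le7$ set

$$\mathcal G_k=e^{C_1/(1+\tau)}(\mathcal E_k+\epsilon I_k),$$

with $\epsilon$ small and then $C_1$ large. Then $\mathcal G_k$ is comparable to $\|u\|_k^2$. Since $\|(u_2,u_3)\|_k\le\|z\|_k$, inequalities (23) and (24) give

$$\mathcal G_k'\le-\kappa\|u\|_{k-1}^2$$

for some $\kappa>0$. Each $\mathcal G_k$ is thus nonincreasing. For $4\le k\le7$,

$$\tau\,\mathcal G_{k-1}(\tau)\le2\int_{\tau/2}^\tau\mathcal G_{k-1}\le C\,\mathcal G_k(\tau/2).$$

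Applying this four times, and using monotonicity for $\tau\le1$, gives $\mathcal G_3(\tau)\le C\vartheta^2(1+\tau)^{-4}$. By Sobolev embedding,

$$\|u(\tau)\|_{C^1}\le C\vartheta\,(1+\tau)^{-2}. \tag{25}$$

For $\vartheta\le\varepsilon_1$ small, (22) holds strictly at $\tau=0$, and (25) improves it. By (23), all Sobolev norms remain bounded while (22) holds. At any finite time we may therefore extend $u$ smoothly to $\mathbb R\times\mathbb T$, solve for a further short time, and restrict to $X\ge b$. So the solution is global in this region and satisfies (25).

The region contains $\{x_1\ge t-\ell\delta\}$. Finally $|\nabla Y|\le C\delta\|u\|_{C^1}$ and $\delta\vartheta=a/\delta$, which gives the stated decay. ∎
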